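\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\l{\lambda}
\def\p{\partial}
\def\li{\langle}
\def\ri{\rangle}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\calF{{\mathcal F}}
\def\calH{{\mathcal H}}
\def\calK{{\mathcal K}}
\def\calL{{\mathcal L}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tr}{tr}

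\begin{document}

\title[Tau functions and root systems]
{Tau functions, root systems, and the classification of soliton hierarchies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Soliton hierarchies and their tau functions are usually constructed from a loop group. We prove a converse. Take any system of Hirota bilinear differential or difference equations for one tau function that has three-soliton solutions and a non-degenerate dispersion variety. We show that this variety has dimension at most two. If it is an irreducible surface, the solitons are of KP, BKP or elliptic BKP type. If it is a curve, it is fibered in root systems of type $A$, $D$, $E$ over rational or elliptic curves. The solitons are then matrix coefficients of the basic representation of a loop algebra, and vector fields on the base act on them by second order differential operators. We determine exactly which irreducible curves occur. If such a curve passes through the origin and has monodromy in the Weyl group, its solitons are Wilson's tau functions for the standard splitting.
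\end{abstract}

\maketitle

\section{Introduction}

Terng and Uhlenbeck \cite{TerUhl16} treat a large class of integrable systems by a single construction. The input is a splitting $L_\pm$ of a loop group and commuting elements $J_1,J_2,\ldots$ of the Lie algebra of $L_+$. Factoring $\exp(\sum t_jJ_j)f^{-1}$ gives solutions, and the central extension gives Wilson's tau function $\tau_f$ \cite{Wil91}. Vector fields in the spectral parameter give a Virasoro action, which in their main examples is by second order differential operators. The Kyoto school \cite{JimMiw83} and Kac and Wakimoto \cite{KacWak89} also begin with a group and end with equations. Does the group have to be there? Sato \cite{Sat81} suggested that every soliton equation has such an origin. In this paper we begin with the equations, and construct the root system, the spectral parameter and the loop group from their solitons.

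We consider an arbitrary system of Hirota bilinear equations
\begin{equation}\label{hier}
P(D)\,\tau\cdot\tau=0,\qquad P\in I.
\end{equation}
There may be infinitely many equations and variables, and some variables may be discrete. The function $1+ce^{k(t)}$ is a solution when the wave vector $k$ is a common zero of $I$. The components of largest dimension of this zero set form the {\it dispersion variety\/} $Y$. The $N$-soliton functions are
\begin{equation}\label{sol}
\tau=\sum_{J\subset\{1,\ldots,N\}}\ \prod_{i,j\in J,\ i<j}a(k_i,k_j)\ \prod_{i\in J}c_ie^{k_i(t)},\qquad k_i\in Y,
\end{equation}
where $a$ is called the {\it phase factor\/}. Our only integrability assumption is Hirota's {\it three-soliton condition\/} \cite{Hir80}, that \eqref{sol} solves \eqref{hier} for $N=3$. We also assume that $Y$ is non-degenerate (Definition \ref{nd}). For irreducible $Y$ this means that $Y$ is finite dimensional and generically reduced, and is invariant under neither a translation nor $k\mapsto 2k$. We prove the following.

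\begin{enumerate}
\item The dimension of $Y$ is at most two. If $Y$ is an irreducible surface, then $a$ is the phase factor of the KP, the BKP, or the elliptic BKP hierarchy (Theorem \ref{surf}).

\item If $Y$ is a curve, there is a map from $Y$ to a curve $B$ whose general fibers are root systems of type $A_r$,$D_r$, $E_6$, $E_7$ or $E_8$. Writing points of $Y$ as pairs of a root and a coordinate on $B$, we have
$$a\big((\a,\l),(\b,\mu)\big)=(\l-\mu)^{(\a,\b)}\cdot(\text{unit}).$$
We call this structure a {\it root curve\/}. Each component of $B$ has genus zero or one (Theorems \ref{roots} and \ref{genus}).

\item Conversely, every connected root curve is the dispersion curve of a non-degenerate system that has $N$-soliton solutions for all $N$ (Theorem \ref{conv}). All the types $A$, $D$, $E$ occur.

\item Vector fields on $B$ move the solitons of a root curve, and they act on $\tau$ by linear differential operators of second order (Theorem \ref{vir}).

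\item The solitons of a root curve are matrix coefficients of the basic representation of the loop algebra of the same type. If the curve is irreducible and passes through the origin, this loop algebra is a sum $\calL_++\calL_-$ of subalgebras with finite dimensional intersection, as Wilson's construction requires. If moreover the monodromy lies in the Weyl group, the solitons are Wilson's functions $\tau_f$ for the standard splitting (Theorem \ref{wil}).
\end{enumerate}

The root system is read off from the divisor of $a$. Let $\li k,l\ri$ be the order of vanishing of $a$ at $(k,l)$. Letting three wave vectors collide gives $\li k,k\ri=2$. At a pole of $a$ two solitons fuse into a third, and $\li\,,\ri$ is additive under fusion. These are essentially the axioms of a simply laced root system, and the spectral parameter labels the classes of solitons that can fuse with one another.

The three-soliton condition has been studied mainly for a single equation. Hietarinta \cite{Hie87}, \cite{Hie97} used it in a computer search in bounded degree, and Hietarinta and Zhang \cite{HieZha12} did the same for difference equations on a small stencil. Newell and Zeng \cite{NewZen86} and, recently, Shi \cite{Shi26a}, \cite{Shi26b} studied its relation to the $N$-soliton conditions. Shi classifies several infinite families of single equations, and collisions and resonances of wave vectors appear in that work too. We know of no earlier classification for systems. One of the equations found by Hietarinta could not be placed in a known hierarchy in \cite{Hie97}. We show that its root system is $D_4$ (Example \ref{hie}).

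Several of our tools are familiar from the opposite direction. Fusion is the soliton resonance of Hirota and Ito \cite{HirIto83}. Zakharov and Schulman \cite{ZakSch80} used resonances to constrain the dispersion laws of integrable equations. In affine Toda theory, where the Lie algebra is given, fusion is governed by addition of roots (\cite{Dor91}, \cite{OTU93}). The correspondence defined by the inner product on a covering by roots is of the kind introduced by Kanev \cite{Kan89}. The equations in (3) are a version of those of \cite{KacWak89}, written as a regularity condition as in \cite{GivMil05}.

Our results concern soliton solutions. We do not claim that \eqref{sol} solves the {\it given\/} equations for $N\geq 4$, since one may add to $I$ any even polynomial that vanishes on all sums of at most three zeros of $I$. It is the hierarchy in (3) that has all the solitons.

The paper is organized as follows. Section \ref{s2} contains definitions and examples, and section \ref{s3} the two basic lemmas. We treat $\dim Y\geq 2$ in section \ref{s4} and construct the root systems in section \ref{s5}. The converse is proved in section \ref{s6}. Sections \ref{s7} and \ref{s8} give the Virasoro action and the relation to Wilson's tau function.

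\section{Bilinear hierarchies and the three-soliton condition}\label{s2}

Let $\calH$ be a complex vector space of finite or countable dimension, and $\Lambda$ a finitely generated abelian group. The {\it times\/} are the elements of $\calH\times\Lambda$, and the {\it wave vectors\/} are the elements of
$$\calK=\calH^*\times\Hom(\Lambda,\C^*).$$
We write $\calK$ additively and denote by $e^{k(t)}$ the character defined by $k$. Derivatives on $\calK$ are taken in the flat local coordinates given by its Lie algebra.

A {\it polynomial\/} on $\calK$ is an element of the algebra generated by the functions $k(y)$, $y\in\calH$, and $e^{k(\nu)}$, $\nu\in\Lambda$. It defines a bilinear differential-difference operator by
$$P(D)\,e^{k(t)}\cdot e^{l(t)}=P(k-l)\,e^{(k+l)(t)}.$$
A {\it bilinear hierarchy\/} is a system \eqref{hier}, where $I$ is a set of even polynomials vanishing at $0$. Let $Z\subset\calK$ be the set of common zeros of $I$.

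\begin{defn}\label{nd}
The hierarchy is {\it non-degenerate\/} if the following hold.
\begin{enumerate}
\item[(N0)] $Z$ is the image of a finite disjoint union of smooth irreducible varieties under an injective map along which all polynomials are regular. Their largest dimension $n$ is positive. The union $Y$ of those of dimension $n$ is the {\it dispersion variety\/}.
\item[(N1)] At a general point $k$ of $Y$, the common kernel of the differentials $dP$, $P\in I$, is $T_kY$.
\item[(N2)] If $U$ is a component of $Y$ and $c\in\calK$ is non-zero, then neither $2U$ nor $U+c$ is contained in $Z$.
\end{enumerate}
It satisfies the {\it three-soliton condition\/} if for general $k_1,k_2,k_3\in Y$ there are numbers $a_{ij}=a(k_i,k_j)$ such that \eqref{sol} is a solution for all $c_1,c_2,c_3$.
\end{defn}

With finitely many variables, (N0) only says that $Z$ is infinite. The coefficients of $c_1c_2$ and $c_1c_2c_3$ in \eqref{hier} give, for all $P\in I$,
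\begin{equation}\label{two}
a(k,l)P(k+l)+P(k-l)=0,
\end{equation}
\begin{equation}\label{three}
\begin{split}
&a_{12}a_{13}a_{23}P(k_1+k_2+k_3)+a_{12}P(k_1+k_2-k_3)\\
&\qquad +a_{13}P(k_1+k_3-k_2)+a_{23}P(k_2+k_3-k_1)=0.
\end{split}
\end{equation}
By (N2), on each component of $Y\times Y$ some $P(k+l)$ is not identically zero. So \eqref{two} determines $a$ as a rational function, and
\begin{equation}\label{odd}
a(k,l)=a(l,k)=a(-k,l)^{-1}.
\end{equation}

\begin{eg} {\bf The KdV hierarchy}

The equations given by $k_1^4-4k_1k_3$ and $k_1^6+4k_1^3k_3-32k_3^2$ form a non-degenerate system. Its dispersion curve is $(k_1,k_3)=(2p,2p^3)$, and $a=(p-p')^2/(p+p')^2$.
\end{eg}

\begin{eg} {\bf The KP and BKP equations} (\cite{JimMiw83})

For $P=k_1^4+3k_2^2-4k_1k_3$ the dispersion variety is the surface $k_j=p^j-q^j$, and
\begin{equation}\label{kp}
a=\frac{(p-p')(q-q')}{(p-q')(q-p')}.
\end{equation}
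For $P=k_1^6-5k_1^3k_3-5k_3^2+9k_1k_5$ it is the surface $k_j=p^j+q^j$, and
\begin{equation}\label{bkp}
a=b(p,p')\,b(p,q')\,b(q,p')\,b(q,q')
\end{equation}
with $b(p,p')=(p-p')/(p+p')$. The {\it elliptic BKP\/} phase factor is \eqref{bkp} with $b(p,p')=\sqrt{\varkappa}\,{\rm sn}(p-p')$, where $\varkappa$ is the modulus. It arises from the free fermions on an elliptic curve of \cite{DJKM83}.
\end{eg}

\begin{rem}
Some condition like (N2) is needed to bound $\dim Y$. A quadratic form $P$ gives the linear equation $P(\p)\ln\tau=0$ in any number of variables, and then $Y$ is a cone. Adding a variable that does not occur in the equations makes $Y$ a cylinder.
\end{rem}

\section{Collision and fusion of solitons}\label{s3}

In sections \ref{s3} and \ref{s4} and in Theorem \ref{roots}, the hierarchy is non-degenerate and satisfies the three-soliton condition. We write $\chi_k=a(k,\cdot)$.

\begin{lem}\label{diag}
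For general $k\in Y$, the function $\chi_k$ is regular at $k$ and vanishes there to order exactly two.
\end{lem}

\begin{proof}
By (N2) some $P\in I$ has $P(2k)\neq0$. So \eqref{two} shows that $a$ is regular at $(k,k)$ and vanishes along the diagonal. The order $e$ of vanishing is even, because $a$ is symmetric.

The component through $k$ is not locally an affine subspace, again by (N2). Hence an arc $k(z)$ in $Y$ through $k$, in a general direction, has $k''(0)\notin T_kY$. By (N1) there is $P\in I$ with $c=-dP(k''(0))\neq0$. Put $k_i=k(z_i)$. The function $P(k_1+k_2-k_3)$ vanishes for $z_3=z_1$ and for $z_3=z_2$, and $d^2P(k',k')=c$ at $z=0$. Therefore
\begin{gather*}
P(k_1+k_2-k_3)=(z_1-z_3)(z_2-z_3)(c+\cdots),\\
a_{12}=(z_1-z_2)^e(c'+\cdots),\qquad c'\neq0.
\end{gather*}
The first term of \eqref{three} has order at least $3e>e+2$, so the terms of order $e+2$ in the other three cancel. For $(z_1,z_2,z_3)=(z,0,-z)$ this says $2-2^e+2=0$. So $e=2$.
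\end{proof}

It is convenient to use generic points. Choose a basis of $\calH$ and a countable algebraically closed field $F_0\subset\C$ over which the span of $I$ and the maps in (N0) are defined. For $k\in\calK$, let $F_k$ be the algebraic closure of the field generated over $F_0$ by the coordinates of $k$. Write $\td$ for transcendence degree over $F_0$.

Since the map in (N0) is injective, a point of $Y$ and its image in $\calK$ generate the same field. So $\td(k)\leq n$ for $k\in Z$, and equality holds exactly when $k$ is a generic point over $F_0$ of a component of $Y$. We then call $k$ {\it generic\/}. The {\it locus\/} of a point over a field is the smallest subvariety defined over that field that contains it.

For generic $k$, let $D_k$ be the divisor of $\chi_k$ on $Y$ with the components defined over $F_0$ omitted. All its components are defined over $F_k$. We have $D_{-k}=-D_k$, and $D_k\neq0$ by Lemma \ref{diag}.

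If $k,l$ are generic and $\td(k,l)=2n-1$, the locus of $(k,l)$ over $F_0$ is a divisor in $Y\times Y$. Let $\li k,l\ri$ be the order of $a$ along it. This is also the multiplicity in $D_k$ of the locus of $l$ over $F_k$, and every component of $D_k$ is such a locus. If $\td(k,l)=2n$, put $\li k,l\ri=0$. By \eqref{odd},
$$\li k,l\ri=\li l,k\ri=-\li -k,l\ri.$$
We say that $k$ and $l$ {\it resonate\/} if $\li k,l\ri<0$.

\begin{lem}\label{fus}
Suppose $k$ and $l$ resonate. Then either $n=1$ and $l=-k$, or $k+l$ is a generic point of $Y$ and
$$\chi_{k+l}=\chi_k\chi_l,\qquad D_{k+l}=D_k+D_l.$$
\end{lem}

\begin{proof}
The function $1/a$ is regular and zero at $(k,l)$. So $s=k+l$ lies in $Z$ by \eqref{two}.

Suppose $\td(s)<n$. Since $\td(k,s)=2n-1$, the point $k$ is generic in its component $U$ over $F_s$. As $k-s=-l\in Z$, we get $U-s\subset Z$. Then $s=0$ by (N2), and $2n-1=n$.

Otherwise $s$ is generic. Let $m$ be generic over $F_kF_l$ in any component of $Y$. Divide \eqref{three} by $a_{12}$ and evaluate at $(k,l,m)$ to get
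$$a(k,m)a(l,m)P(s+m)+P(s-m)=0,\qquad P\in I.$$
By \eqref{two}, $a(s,m)=a(k,m)a(l,m)$.
\end{proof}

\section{Dispersion varieties of dimension greater than one}\label{s4}

\begin{thm}\label{surf}
Suppose $n\geq2$. Then $n=2$. There is a smooth projective curve $C$, possibly disconnected, with an involution $p\mapsto\bar p$ and a vector valued rational $1$-form $\omega$, such that the following hold.
\begin{enumerate}
\item $Y$ is birational to a union of components of $\Sym^2C$. If $k$ corresponds to $\{p,q\}$, then $-k$ corresponds to $\{\bar p,\bar q\}$ and $dk=\omega(p)+\omega(q)$.
\item The function $a$ has a simple zero where the two pairs have a common point, and a simple pole where one contains $p$ and the other contains $\bar p$. Any other zero or pole depends on one argument only.
\item If $Y$ is irreducible, then $a$ is the KP, the BKP, or the elliptic BKP phase factor.
\end{enumerate}
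\end{thm}

\begin{proof}
All fields in this proof are algebraically closed and contain $F_0$.

\smallskip
{\it Step 1. The components of $D_k$ are not all defined over one field $E\subset F_k$ with $\td E\leq1$.}

Suppose they are, and let $H$ be a component through $k$. It has positive multiplicity, and $k$ is a generic point of $H$ over $E$. Let $k'$ be a generic point of $H$ over $F_k$. Some automorphism of $\C$ over $E$ takes $k$ to $k'$, so $D_{k'}=D_k$. But $k$ and $-k'$ resonate. By Lemma \ref{fus}, $k-k'$ is generic and $D_{k-k'}=0$, a contradiction.

\smallskip
{\it Step 2. The two halves of $D_k$.}

Every generic $k$ resonates with some $l$, because $D_k\neq0$. For any such $l$ put $m=-k-l$. Then $m$ is generic and
\begin{equation}\label{tri}
D_k+D_l+D_m=0.
\end{equation}
Any two of $k,l,m$ have transcendence degree $2n-1$. So the fields
$$E_{kl}=F_k\cap F_l,\qquad E_{km}=F_k\cap F_m,\qquad E_{lm}=F_l\cap F_m$$
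have transcendence degree at most one. By \eqref{tri}, each component of $D_k$ is defined over $E_{kl}$ or over $E_{km}$, and similarly for $l$ and $m$. By Step 1, the three fields are distinct and have transcendence degree one. Hence any two meet in $F_0$.

Thus $D_k=A+A'$, where $A$ and $A'$ are non-zero and their components are defined over $E_{kl}$ and $E_{km}$ respectively. These fields are the algebraic closures of the fields of definition of the components of $D_k$, so they depend only on $k$. We call $A$ and $A'$ the {\it halves\/} of $k$. By \eqref{tri}, resonating points $k,l$ have opposite halves over $F_k\cap F_l$.

\smallskip
{\it Step 3. $n=2$.}

Let $E$ be generated by the three fields. Over $E$ the pair $(k,l)$ has transcendence degree at least $2n-4$, and each of $k,l,m$ has at most $n-2$. So the loci $Y_k,Y_l,Y_m$ over $E$ have dimension $n-2$, and $(k,l)$ is generic in $Y_k\times Y_l$. Since $k+l=-m$, the tangent spaces of these loci at $k,l,m$ are the same subspace $T$ of the Lie algebra of $\calK$.

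By dimension, $Y_k$ is already the locus of $k$ over the subfield of $F_k$ generated by $E_{kl}$ and $E_{km}$. So $T$ is defined over $F_k$. It is likewise defined over $F_l$ and $F_m$, hence over $F_0$. Therefore $T$ is tangent to the component $U$ through $k$ on a dense open set. Integrating gives $U+c\subset Z$ for small $c\in T$. By (N2), $T=0$.

\smallskip
{\it Step 4. The divisor of $a$.}

Let $A$ be a half of $k$ and $A'$ a half of $l$, both over the same field $E$. Let $H_k,H_l$ be the loci of $k,l$ over $E$, which are curves. Replacing $l$ by a conjugate over $E$, we may assume that $k$ and $l$ are independent over $E$. Then $\li k,l\ri$ is the multiplicity of $H_l$ in $A$, and also that of $H_k$ in $A'$. So it depends only on $A$ and $A'$, and we denote it by $\li A,A'\ri$. By Step 2, it can be negative only if $A'=-A$, and positive only if $A'=A$.

Every component $H$ of $A$ is one of these curves $H_l$. Indeed, let $l$ be generic in $H$ over $F_k$. It has transcendence degree one over $E$, so $E\subset F_l$. As $k$ resonates with $l$ or $-l$, the point $l$ has a half over $F_k\cap F_l=E$. Since $A\neq0$, it follows that $\li A,A\ri>0$.

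Now let $A_1,A_2$ be the halves of $k$. The components of $D_k$ through $k$ are the loci of $k$ over the two corresponding fields, and these are smooth at $k$. Lemma \ref{diag} gives $\li A_1,A_1\ri+\li A_2,A_2\ri=2$. So $\li A,A\ri=1$ for every half $A$.

\smallskip
{\it Step 5. The curve $C$.}

The halves form finitely many orbits under $\Aut(\C/F_0)$. The field of definition of each is finitely generated of transcendence degree one. So they are the generic points of a smooth projective curve $C$ over $F_0$, with involution $A\mapsto-A$.

Let $k$ have halves $p,q\in C$. It is algebraic over $F_0(p,q)$, so $dk=\omega_1+\omega_2$ with $\omega_1$ a multiple of $dp$ and $\omega_2$ a multiple of $dq$. Let $k'$ have halves $p,q'$, with $p,q,q'$ independent. By Step 4 and Lemma \ref{fus}, $k-k'$ has halves $q,\bar q'$. So it is algebraic over $F_0(q,q')$, and $k$ and $k'$ have the same $\omega_1$. Thus $\omega_1$ depends only on $p$, and defines a rational form $\omega$ on $C$.

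If $k$ and $k'$ have the same two halves, then $d(k-k')=0$. So $k-k'$ is defined over $F_0$, and it vanishes by (N2). This proves (1), and (2) is Step 4.

\smallskip
{\it Step 6. The irreducible case.}

By \eqref{odd}, the order of $a$ along a divisor $Y\times H$ is its own negative. So (2) describes the whole divisor of $a$.

Suppose $Y$ is birational to $C_1\times C_2$, where $C_1\neq C_2$ are the components of $C$. If the involution preserved $C_1$, the fusion of $\{p,q\}$ and $\{\bar p,q'\}$ would lie in $\Sym^2C_2$. So it exchanges $C_1$ and $C_2$. Write the points of $Y$ as $\{p,\bar q\}$ with $p,q\in C_1$. As a function of $p$, the phase factor has divisor $p'-q'$. So $C_1=\PP^1$ and $a$ is a constant multiple of \eqref{kp}.

Otherwise $C$ is connected. Then $p'+q'$ is linearly equivalent to $\bar p'+\bar q'$ for general $p',q'$, so the genus is at most one. In genus zero we may take $\bar p=-p$. In genus one $p-\bar p$ is constant, so the involution is translation by a half period. Hence $a$ is a constant multiple of \eqref{bkp}, with $b$ rational or elliptic. In each case the constant is $1$, because $\chi_{k+l}=\chi_k\chi_l$.
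\end{proof}

\section{Root systems constructed from dispersion curves}\label{s5}

Let $R$ be an irreducible simply laced root system with $(\a,\a)=2$, rank $r$, Coxeter number $h$ and Weyl group $W$. Then $|R|=rh$, and each root has inner product $-1$ with exactly $2h-4$ roots.

A map $\phi$ from $R$ to an abelian group is {\it additive\/} if it extends to a homomorphism on the root lattice. By induction on height, it suffices that $\phi$ is odd and that $\phi(\a+\b)=\phi(\a)+\phi(\b)$ whenever $\a+\b$ is a root. For maps to $\C^*$ we say {\it multiplicative\/}. Let $\fh$ be the space of additive complex functions. Then
\begin{equation}\label{kill}
\sum_{\a\in R}(\a,\b)\,\phi(\a)=2h\,\phi(\b),\qquad \phi\in\fh.
\end{equation}

\begin{defn}
A {\it root covering\/} of type $R$ is a finite map $\pi:X\to B$ of smooth projective curves, with $B$ connected, which over the complement $B^\circ$ of a non-empty finite set $S$ is the covering with fiber $R$ given by a homomorphism $\pi_1(B^\circ)\to\Aut(R)$. Put $X^\circ=\pi^{-1}(B^\circ)$. Over a disc in $B^\circ$ with coordinate $\l$, we write the points of $X$ as $(\a,\l)$.

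A {\it phase factor\/} is a symmetric rational function $a$ on $X\times X$ with the following properties. It is multiplicative on the fibers of $\pi$ in each argument. On $X^\circ\times X^\circ$ it has no zeros or poles where $\pi(p)\neq\pi(p')$. Over each disc in $B^\circ$,
\begin{equation}\label{loc}
a\big((\a,\l),(\b,\mu)\big)=(\l-\mu)^{(\a,\b)}\,u_{\a\b}(\l,\mu)
\end{equation}
with $u_{\a\b}$ holomorphic and nowhere zero. A {\it root curve\/} is a root covering with a phase factor.
\end{defn}

We denote the monodromy group by $\Gamma$ and the local monodromy at $b\in S$ by $w_b$. Functions and forms on $X$ are called additive or multiplicative if they are so on the fibers.

\begin{rem}\label{uniq}
Suppose $X$ is connected. Since $a(p,-p')=a(p,p')^{-1}$, the function $a$ has no zero or pole along any $\{x\}\times X$. So the covering determines $a$ up to a constant multiplicative function. Such a constant is $\pm1$, and it is $1$ if $R\neq A_1$.
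\end{rem}

The following is the main result of the paper.

\begin{thm}\label{roots}
Suppose a non-degenerate bilinear hierarchy satisfies the three-soliton condition and $\dim Y=1$. Then the smooth projective model of $Y$, with the function $a$, is a disjoint union of root curves of types $A$, $D$, $E$. The wave vector is additive on each of them. Between different root curves, every zero or pole of $a$ depends on one argument only.
\end{thm}

\begin{proof}
The number $\li k,l\ri$ is now defined for all generic $k,l$, and it is the multiplicity of the point $l$ in $D_k$. By Lemma \ref{diag}, $\li k,k\ri=2$. If $\li k,l\ri<0$ and $l\neq-k$, then Lemma \ref{fus} gives
$$2=\li k+l,k+l\ri=4+2\li k,l\ri.$$
Hence $\li k,l\ri\in\{0,\pm1\}$ whenever $l\neq\pm k$.

Join two generic points if their pairing is non-zero. Each point has finitely many neighbors. Let $R$ be a connected component of this graph. We claim that $R$ has diameter at most two. Suppose $k,l,m,m'$ were a shortest path. Then $\li k,m\ri=\li l,m'\ri=0$, so $m\neq\pm l$. Changing the sign of $m$, we may assume $\li l,m\ri=-1$. Then $l+m$ is a neighbor of both $k$ and $m'$, a contradiction. So $R$ is finite.

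The map $k\mapsto D_k$ is injective, because $k$ is the only point of multiplicity two in $D_k$. On the real span of $\{D_k\mid k\in R\}$, let $s_k$ be the reflection that sends $D$ to $D-mD_k$, where $m$ is the multiplicity of $k$ in $D$. By Lemma \ref{fus}, $s_k(D_l)$ is $D_l$, $D_{l\pm k}$ or $D_{-l}$. So the $D_k$ form a reduced root system with Cartan integers $\li k,l\ri$. These are symmetric and the graph is connected. Therefore $R$ is irreducible and simply laced, with inner product $\li\,,\ri$. By Lemma \ref{fus} again, the inclusion $R\to\calK$ is additive and $k\mapsto\chi_k$ is multiplicative.

Let $X$ be the smooth projective model of $Y$. The relation of lying in the same $R$ is the square of the algebraic correspondence $\li k,l\ri\neq0$. So sending $k$ to its class is a rational map from $X$ to a union of symmetric powers of $X$. Let $B$ be the normalization of the image. Then $\pi:X\to B$ is finite and its generic fibers are the classes. The pairing is the order of $a$ along the components of $X\times_BX$, so the monodromy preserves it. All remaining zeros and poles of $a$ depend on one argument. Let $S$ contain their images, the branch points, and the images of the points where the wave vector is undefined. Then each component of $B$ gives a root curve.
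\end{proof}

Next we determine which coverings can occur.

\begin{thm}\label{genus}
Let $\pi:X\to B$ be a root covering, and $g_B$ the genus of $B$.
\begin{enumerate}
\item If it has a phase factor, then
\begin{equation}\label{rh}
\sum_{b\in S}\codim\fh^{w_b}=(2-2g_B)\,r-2\dim\fh^\Gamma.
\end{equation}
So either $B=\PP^1$, or $B$ is elliptic and $\pi$ is unramified.
\item If $B=\PP^1$, $\Gamma\supset W$, and \eqref{rh} holds, then it has a phase factor.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\tilde X\to B$ be the Galois covering with group $\Gamma$. The additive holomorphic $1$-forms on $X$ are the $\Gamma$-invariant $\fh$-valued holomorphic forms on $\tilde X$. Since $\fh$ is a real representation, they make up half of $(H^1(\tilde X,\C)\otimes\fh)^\Gamma$. The Euler characteristic of $(H^*(\tilde X,\C)\otimes\fh)^\Gamma$ is $(2-2g_B)r-\sum\codim\fh^{w_b}$, and the terms of degree $0$ and $2$ are $\fh^\Gamma$. So \eqref{rh} holds if and only if $X$ has no non-zero additive holomorphic form.

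(1) Let $\omega=\omega(\a,\l)\,d\l$ be such a form. For general $\mu$, the function $p\mapsto\p_\mu\ln a(p,(\b,\mu))$ has poles only at the points $(\a,\mu)$, with principal parts $-(\a,\b)/(\l-\mu)$. Multiply it by $\omega$. The residue theorem and \eqref{kill} give $2h\,\omega(\b,\mu)=0$.

(2) For $R=A_1$ take the KdV phase factor. Let $R\neq A_1$. The curve $X$ is connected. Let $D$ be the divisor on $X\times X$ supported on $X\times_BX$ with multiplicities $(\a,\b)$. Its fibers $D_l$ define a morphism from $X$ to its Jacobian, which pulls holomorphic forms back to additive ones. So the morphism is constant, and being additive it is zero. By symmetry and the seesaw principle, $D$ is the divisor of a function $a$. This function is symmetric, because it has even order along the diagonal.

Scale $a$ so that the constant $a(p,l)a(-p,l)$ is $1$. The group $W$ is transitive on unordered triples of roots with sum zero. So $a(p_1,l)a(p_2,l)a(p_3,l)$, which has no zeros or poles, is the same constant for all such triples. Replacing $l$ by $-l$ shows that it is $\pm1$. Then $a$ or $-a$ is multiplicative.
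\end{proof}

\begin{eg}\label{gh} {\bf The $G$-hierarchy}

Let $\epsilon$ be a bimultiplicative function on the root lattice with values $\pm1$ and $\epsilon(\a,\b)\epsilon(\b,\a)=(-1)^{(\a,\b)}$. Then $X=R\times\PP^1$ with $a=\epsilon(\a,\b)(\l-\mu)^{(\a,\b)}$ is a root curve. Its additive functions are the elements of $\fh[\l]$, which generate the $G$-hierarchy of \cite{TerUhl16}.
\end{eg}

\begin{eg}\label{cox} {\bf Connected root curves of every type}

Take $r+1$ branch points on $\PP^1$, with monodromies the simple reflections and the inverse of their product. A Coxeter element fixes no non-zero vector, so both sides of \eqref{rh} are $2r$. By Theorem \ref{genus}(2) this is a root curve.
\end{eg}

\begin{eg}\label{hie} {\bf Hietarinta's equation}

Let $P=k_1^4-k_1k_2^3+P_2$, with $P_2$ a general quadratic form. It satisfies the three-soliton condition \cite{Hie87}. The curve $Y$ is an irreducible quartic with a node at $0$. It is asymptotic to four lines through $0$, which are not harmonic. The curves $Y$ and $Y-l$ meet at four points at infinity, and doubly at $0$ and at $-l$. So at most eight points $k$ have $\li k,l\ri=-1$.

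Let $l$ go to infinity along one line. For each ordered pair of the other lines there is $k\in Y$ near the first with $k+l\in Y$ near the second. On the branch of $l$ itself, the distance to the line is asymptotic to a constant over the coordinate $x$ along the line. The equation $1/x+1/x'=1/(x+x')$ then gives two more points, with $x/x'\to e^{\pm2\pi i/3}$. In all eight cases $k-l\notin Y$ and $|k|$ is comparable to $|l|$.

So $2h-4=8$, and the four points at infinity form a fiber of $\pi$ with equal ramification indices. Thus $h=6$ and $4$ divides $|R|$. This excludes $A_5$, and hence $R=D_4$.
\end{eg}

\section{Soliton hierarchies constructed from root curves}\label{s6}

Let $X$ be a connected root curve. By \eqref{loc}, $\theta=u_{\a\a}(\l,\l)\,d\l^2$ is a nowhere vanishing quadratic differential on $X^\circ$. For a function $\psi$ on the sheets over an open set of $B$, define a quadratic differential on that set by
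$$T(\psi)=\tr\Big(\theta\,\psi-\frac1{4h}(d\ln\psi)^2\Big),$$
where $\tr$ is the sum over the sheets.

\begin{lem}\label{cancel}
Let $l\in X^\circ$, and let $\psi$ be multiplicative and holomorphic over a neighborhood of $\pi(l)$. Then $\psi(l)\,T(\psi\chi_l)+T(\psi/\chi_l)$ is regular at $\pi(l)$.
\end{lem}

\begin{proof}
Let $l=(\b,0)$. The functions $u_{\a\b}$ are bimultiplicative and satisfy $u_{\a\b}(\l,\mu)=(-1)^{(\a,\b)}u_{\b\a}(\mu,\l)$.

Consider the terms with $\theta$. If $(\a,\b)=-1$, the sheet $\a$ in the first summand and the sheet $\a+\b$ in the second have simple poles. Their coefficients are $\psi(\a+\b)u_{\a\a}u_{\a\b}$ and $\psi(\a+\b)u_{\a\a}u_{\b\a}$, evaluated at $0$. These cancel.

Let $\xi$ and $\eta$ be the logarithmic derivatives at $\l=0$ of $\psi(\b,\l)$ and $u_{\b\b}(\l,0)$. That of $u_{\b\b}(\l,\l)$ is $2\eta$. So the sheet $-\b$ in the first summand and the sheet $\b$ in the second have principal part
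$$\psi(l)\Big(\frac1{\l^2}+\frac{\eta+\xi}{\l}\Big)+\Big(\frac1{\l^2}+\frac{\eta-\xi}{\l}\Big).$$
By \eqref{kill}, $\frac1{4h}\tr(d\ln\psi\chi_l^{\pm1})^2$ has principal part $\l^{-2}+(\eta\pm\xi)\l^{-1}$. So all poles cancel.
\end{proof}

Let $\calH$ be the space of additive regular functions on $X^\circ$. These are the sections of a vector bundle on the affine curve $B^\circ$, so their jets at finitely many points of $B^\circ$ can be prescribed. Near $x\in\pi^{-1}(S)$, with local coordinate $z$, Remark \ref{uniq} gives an expansion
$$a(p,\cdot)=\chi_x\exp\sum_{j\geq1}\phi_{x,j}\,z(p)^j,\qquad\phi_{x,j}\in\calH.$$
Let $\Lambda$ be the group generated by the functions $\chi_x$. A time $s=(y,\nu)$ defines the multiplicative function $e^s=\nu e^y$ on $X^\circ$. Evaluation at $l\in X^\circ$ is a wave vector $k_l$.

For any wave vector $\kappa$, let $\chi_\kappa$ be the collection of formal series
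$$e^{\kappa(\chi_x)}\exp\sum_{j\geq1}\kappa(\phi_{x,j})z^j,\qquad x\in\pi^{-1}(S).$$
It is multiplicative, and for $\kappa=k_l$ it is the expansion of $\chi_l$. We have
\begin{equation}\label{res}
\sum_x\Res_x\,y\,d\ln\chi_\kappa=-2h\,\kappa(y),\qquad y\in\calH.
\end{equation}
For $\kappa=k_l$ this is the residue theorem and \eqref{kill}. Both sides are values of $\kappa$ on elements of $\calH$, so it holds for all $\kappa$. In particular, $\chi_\kappa$ determines $\kappa$.

Put
$$\Phi_\kappa(s)=e^{\kappa(s)}T(e^{2s}\chi_\kappa)+e^{-\kappa(s)}T(e^{2s}/\chi_\kappa).$$
Let $I_X$ be the set of Taylor coefficients in $\sigma$ of the functions
\begin{equation}\label{kw}
\kappa\mapsto\sum_{b\in S}\Res_b\,v\,\Phi_\kappa(\sigma y,\nu),
\end{equation}
where $y\in\calH$, $\nu\in\Lambda$, and $v$ is a regular vector field on $B^\circ$. These are even polynomials, and they vanish at $0$ by the residue theorem.

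\begin{thm}\label{conv}
Let $X$ be a connected root curve. The hierarchy $I_X$ is non-degenerate, with dispersion variety $\{k_l\mid l\in X^\circ\}$. For every $N$ and all $p_1,\ldots,p_N$ in distinct fibers of $X^\circ$, the function \eqref{sol} with $k_i=k_{p_i}$ is a solution.
\end{thm}

\begin{proof}
{\it The solitons.} Write \eqref{sol} as $\sum_JA_J$, and put $k_J=\sum_{i\in J}k_i$ and $\chi_J=\prod_{i\in J}\chi_{p_i}$. By the residue theorem it suffices to show that
$$\sum_{J,J'}A_JA_{J'}\,e^{(k_J-k_{J'})(s)}\,T(e^{2s}\chi_J/\chi_{J'})$$
is regular on $B^\circ$. A pole at $\pi(p_i)$ comes only from terms where $i$ lies in exactly one of the two sets. Pair $(J\cup\{i\},J')$ with $(J,J'\cup\{i\})$. The ratio of their coefficients is $\psi(p_i)$, where $\psi=e^{2s}\chi_J/\chi_{J'}$. So the poles cancel by Lemma \ref{cancel}.

\smallskip
{\it The zeros of $I_X$.} Let $\kappa$ be a common zero. By Serre duality, each Taylor coefficient of $\Phi_\kappa(\sigma y,\nu)$ is the expansion at $S$ of a regular quadratic differential on $B^\circ$. Put $c=\kappa(y)$. As a function of $\sigma$, $\Phi_\kappa(\sigma y,1)$ is the sum of
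$$\theta(p')\chi_\kappa(p')^{\pm1}e^{(2y(p')\pm c)\sigma}$$
over the points $p'$ of a fiber, plus quadratic polynomials times $e^{\pm c\sigma}$. Apply the polynomial in $\p_\sigma$ that kills all these terms except the one with exponent $2y(p)+c$. Its coefficients are regular functions of $p\in X^\circ$. We find that
\begin{equation}\label{reg}
\chi_\kappa\,\Pi_y\ \text{ extends to a regular function on }X^\circ,
\end{equation}
where
$$\Pi_y(p)=y(p)^3\,(y(p)+c)^3\prod_{p'\neq p}\big(y(p)-y(p')\big)\prod_{p'}\big(y(p)-y(p')+c\big).$$

Suppose $\kappa\neq0$ on $\calH$. Then $\Pi_y\not\equiv0$ for some $y$, so $\chi_\kappa$ is rational. It is not constant by \eqref{res}, so it has a pole $p\in X^\circ$. Then $\Pi_y(p)=0$ for all $y$, and one of its linear factors vanishes identically. Hence on $\calH$ either $\kappa=k_{-p}$, or $\kappa=k_{p'}-k_p$ with $p'$ in the fiber of $p$.

In the second case $\Pi_y$ has a simple zero at $p$ for suitable $y$, so the pole is simple. Also $\chi_\kappa$ is a constant multiple of $\chi_{p'}/\chi_p$, whose order at $p$ is $(p,p')-2$. So $(p,p')=1$ and $p'-p$ is a root. In both cases $\chi_\kappa=\zeta\chi_l$ for some $l\in X^\circ$ and some constant $\zeta$. The double pole of $\Phi_\kappa(0,1)$ at $\pi(l)$ has coefficient $\zeta+\zeta^{-1}-2$. So $\zeta=1$ and $\kappa=k_l$.

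Suppose $\kappa=0$ on $\calH$. The same elimination with $c=0$ shows that $e^{\kappa(\nu)}\chi_\kappa+e^{-\kappa(\nu)}\chi_\kappa^{-1}$ is rational for each $\nu$. If $2\kappa\neq0$, then $\chi_\kappa$ is rational. It is then a constant multiplicative function, so $\chi_\kappa^2=1$, a contradiction. Thus these zeros form a finite set, and (N0) holds. Condition (N2) holds because the values of elements of $\calH$ on different fibers are independent.

\smallskip
{\it Condition (N1).} Let $\dot\kappa$ be killed by the differentials of $I_X$ at $k_l$, and let $\phi$ be the variation of $\ln\chi_\kappa$. Then \eqref{reg} holds to first order, that is,
$$\chi_l\big(\phi\,\Pi_y+\dot\kappa(y)\,\p_c\Pi_y\big)\ \text{ is regular on }X^\circ.$$
So $\phi$ is a rational additive function with poles only over $\pi(l)$.

If $R\neq A_1$, take $p$ with $(p,l)=-1$. For general $y$ the function $\chi_l\Pi_y$ is a unit at $p$, and we get $\dot\kappa(y)=y'(l)\Res_p\phi\,d\l$, where $y'=dy/d\l$. If $R=A_1$, then $\chi_l\Pi_y$ has a simple zero at $-l$ and $\chi_l\p_c\Pi_y$ is regular there. So $\phi$ has at most simple poles at $\pm l$, and \eqref{res} again shows that $\dot\kappa(y)$ is a fixed multiple of $y'(l)$. After subtracting a tangent vector of the curve, $\dot\kappa$ vanishes on $\calH$. Then $\phi$ is constant and additive. So $\phi=0$ and $\dot\kappa=0$.
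\end{proof}

By Theorems \ref{roots} and \ref{conv}, an irreducible curve with a function $a$ comes from a non-degenerate hierarchy with three-soliton solutions if and only if it is a root curve.

\section{Virasoro actions}\label{s7}

Let $X$ be any root curve, and $\calH$ the space of additive regular functions on $X^\circ$. We regard \eqref{sol} as a function of $t\in\calH$, with $k_i(t)=t(p_i)$. A regular vector field $v$ on $B^\circ$ lifts to $X^\circ$ and acts on $\calH$. Put
$$Q_v(p,p')=(v_p+v_{p'})\ln a(p,p').$$

\begin{thm}\label{vir}
The function $Q_v$ is a finite sum $\sum_j y_j(p)y_j'(p')$ with $y_j,y'_j\in\calH$. The operators
$$L_v=\p_{v(t)}+\frac12\sum_j\p_{y_j}\p_{y'_j}$$
satisfy $[L_v,L_w]=-L_{[v,w]}$. They are tangent to the family of $N$-soliton functions:
\begin{equation}\label{move}
L_v\tau=\sum_{i=1}^N\Big(v_{p_i}+\frac12Q_v(p_i,p_i)\,c_i\frac{\p}{\p c_i}\Big)\tau.
\end{equation}
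\end{thm}

\begin{proof}
By \eqref{loc}, the only possibly singular term of $Q_v$ on $X^\circ\times X^\circ$ is $(\a,\b)(v(\l)-v(\mu))/(\l-\mu)$, and this is regular. Since $Q_v$ is additive in each argument, it lies in $\calH\otimes\calH$.

The operator $L_v$ multiplies the term $J$ of \eqref{sol} by
$$\sum_{i\in J}v(t)(p_i)+\frac12\sum_{i,j\in J}Q_v(p_i,p_j),$$
and so does the right side of \eqref{move}. The bracket relation follows from $[\p_{v(t)},\p_y]=-\p_{v(y)}$ and $(v_p+v_{p'})Q_w-(w_p+w_{p'})Q_v=Q_{[v,w]}$.
\end{proof}

If $B=\PP^1$ and $\infty\in S$, the fields $\l^{j+1}\p_\l$, $j\geq-1$, give an action of the positive half of the Virasoro algebra. In Example \ref{gh} we get $Q_v=(\a,\b)\sum_{i=0}^j\l^i\mu^{j-i}$, and the operators have the form found in \cite{TerUhl16} for $GL(n,\C)$.

\section{Wilson's tau functions for root curves}\label{s8}

Let $X$ be a root curve, $\fg\supset\fh$ the simple Lie algebra of type $R$, and $G$ the simply connected group. Choose a disc $\Delta\subset B^\circ$ with a coordinate $\l$ in which $\Delta$ contains $|\l|\leq1$. If $B=\PP^1$, take $\l$ to be a global coordinate with $\infty\in B^\circ$.

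Over $\Delta$, every time of a hierarchy with dispersion curve $X$ is given by a holomorphic map $t(\l)=\sum_{m\geq0}t_m\l^m$ to $\fh$, because the wave vector is additive. We consider solitons with parameters $p_i=(\a_i,\l_i)$, where $1>|\l_1|>\cdots>|\l_N|$. All others are obtained from these by analytic continuation.

Put $\calL=\fg((\l))$ and $\calL_+=\fg[[\l]]$. Let $\calF$ be the basic representation of the central extension of $\calL$, with vacuum $v_0$ killed by $\calL_+$. Let $v_0^*$ be the functional killed by $\fg[\l^{-1}]$ with $v_0^*(v_0)=1$. For $x\in\fg$ write $x(\mu)=\sum_n(x\l^n)\mu^{-n-1}$.

We use the Frenkel--Kac construction \cite{FreKac80}. It identifies $\calF$ with the span of the functions $e^{\b(t_0)}$, for $\b$ in the root lattice, times polynomials in $t_1,t_2,\ldots$. The algebra $\fh[[\l]]$ acts by differentiation, and for suitable root vectors $e_\a$,
\begin{equation}\label{fk}
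e_{\a_1}(\l_1)\cdots e_{\a_N}(\l_N)v_0=\prod_{i<j}\epsilon(\a_i,\a_j)(\l_i-\l_j)^{(\a_i,\a_j)}\prod_ie^{\a_i(t(\l_i))}.
\end{equation}

The function $u_{\a\b}/\epsilon(\a,\b)$ is symmetric and bimultiplicative. Taking logarithms on pairs of simple roots, we write it as $e^q$, where
$$q=\sum_{m,n\geq0}q_{mn}(\a,\b)\l^m\mu^n$$
is symmetric and bilinear. Define a functional on $\calF$ and normalized root currents by
$$\Omega(\phi)=\Big(\exp\Big(\frac12\sum q_{mn}(\p_{t_m},\p_{t_n})\Big)\phi\Big)(0),\qquad E(p)=e^{-q(p,p)/2}e_\a(\l),$$
where $p=(\a,\l)$. Then $\Omega(E(p_1)\cdots E(p_N)v_0)=\prod_{i<j}a(p_i,p_j)$ by \eqref{fk}. So the solitons of every root curve are matrix coefficients:
\begin{equation}\label{mc}
\tau(t)=\Omega\Big(\exp(t)\prod_{i=1}^N\big(1+c_iE(p_i)\big)\,v_0\Big).
\end{equation}

Let $\calL_-$ be the subalgebra of all $\xi\in\calL$ with $\Omega\circ\xi\in\C\,\Omega$. The central extension splits over $\calL_-$, by lifting $\xi$ so that it kills $\Omega$.

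We say that $X$ {\it passes through the origin\/} if $\chi_{x_0}=1$ for some $x_0\in X$. This holds if $X$ is an irreducible dispersion curve along which $k\to0$ at $x_0$. Indeed, write $k=z^jw+\cdots$. For general $l$, (N1) and (N2) give $P\in I$ with $dP_l(w)\neq0$, and then $-P(l-k)/P(l+k)\to1$. By \eqref{loc} the monodromy at $\pi(x_0)$ is non-trivial, so $B=\PP^1$.

\begin{thm}\label{wil}
Let $X$ be a connected root curve that passes through the origin.
\begin{enumerate}
\item $\calL=\calL_++\calL_-$, and evaluation at $\l=0$ embeds $\calL_+\cap\calL_-$ in $\fg$.
\item If $\Gamma\subset W$, then $\Omega=v_0^*\circ g$ for a holomorphic map $g:\Delta\to G$ with $g(0)=1$.
\item Suppose $\Gamma\subset W$. Let $y_j:\Delta\to\fh$ be linearly independent and holomorphic, and put $J_j=\Ad(g)y_j$. For small $c_1,\ldots,c_N$ there is a rational loop $f\in L_-(G)$ such that
$$\tau\Big(\sum s_jy_j\Big)=\tau(0)\,\tau_f(s),$$
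where $\tau_f$ is Wilson's tau function for the standard splitting of $L(G)$ and the vacuum sequence $\{J_j\}$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $y$ be a rational additive function and $\omega$ a rational $1$-form on $X$, both regular over $\Delta\setminus\{0\}$. Put
$$\xi_{y,\omega}=y+\sum_\a\frac{\omega}{d\l}(\a,\l)\,e^{-q(p,p)/2}e_\a\in\calL,\qquad p=(\a,\l).$$
Let $w=E(p_1)\cdots E(p_N)v_0$ and $\chi=\prod\chi_{p_i}$. The definition of $\Omega$, with \eqref{fk} and \eqref{kill}, gives
$$\Omega(\xi_{y,\omega}\,w)=\frac{\Omega(w)}{2\pi i}\oint_{|\l|=1}\tr\Big(\omega\chi+\frac1{2h}\,y\,d\ln\chi\Big).$$
The coefficients of the vectors $w$ span $\calF$. So $\xi_{y,\omega}\in\calL_-$ provided that, for all such $\chi$, the form
\begin{equation}\label{form}
\tr\Big(\omega(\chi-1)+\frac1{2h}\,y\,d\ln\chi\Big)
\end{equation}
is holomorphic on $|\l|\geq1$, including $\infty$.

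This holds if, away from the fiber over $0$, the function $y$ is regular and $\omega$ has at most a simple pole at $x_0$. Such forms $\omega$ exist with any principal parts over $0$. So do such functions $y$, as combinations of $\p_\mu^j\ln a(\cdot,(\b,\mu))|_{\mu=0}$ with $j\geq1$. Hence $\calL=\calL_++\calL_-$.

Let $\xi=x\l^n+\cdots$ lie in $\calL_-$, with $n\geq1$. Since $\xi v_0=0$ and $\Omega(v_0)=1$, we have $\Omega\circ\xi=0$. Applying this to $(x'\l^{-n})v_0$ gives $n(x,x')=0$ for all $x'\in\fg$. So $x=0$.

\smallskip
(2) Suppose first that every non-trivial $w_b$ is a reflection. By \eqref{rh} there are $2r$ branch points. If $w_b=s_\g$, let $x\in X$ be the point where the sheets $\pm\g$ meet, and let $O$ be the set of these $2r$ points. Take $z$ with $z^2=\l-b$. Comparing divisors, we have
\begin{equation}\label{ram}
a\big((\g,z'),(\a,z)\big)=\Big(\frac{z'-z}{z'+z}\Big)^{(\g,\a)}\cdot(\text{unit}).
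\end{equation}
So $\chi_x$ is constant. It equals $1$ by Remark \ref{uniq} if $R\neq A_1$. If $R=A_1$, then $a$ is plus or minus the KdV phase factor, and the sign is plus because $\chi_{x_0}=1$.

Let $\omega$ have at most double poles at $O$ and no other poles. Put
$$y=\sum_{x\in O}\Res_{p=x}\,\omega(p)\ln a(p,\cdot),$$
where the logarithm vanishes at $p=x$. We claim that \eqref{form} is holomorphic at each branch point. Write $\omega=(cz^{-2}+\cdots)dz$ and $\chi=1+\phi z+\cdots$ at $x$. The sheets $\pm\g$ contribute $2c\phi\,dz/z$ to the first term. By \eqref{ram}, $y(\a,z)+2c(\g,\a)/z$ is holomorphic. So the second term contributes $-2c\phi\,dz/z$ by \eqref{kill}. This proves the claim. Hence $\l^{-n}\xi_{y,\omega}\in\calL_-$ for all $n\geq0$.

A reflection acts on $R$ as a product of $2h-3$ disjoint transpositions. So the genus of $X$ satisfies $g_X-1=rh-3r$, and the space of forms $\omega$ has dimension
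$$g_X-1+4r=rh+r=\dim\fg.$$
By (1), the elements $\xi_{y,\omega}$ make up all of $\calL_+\cap\calL_-$, and evaluation at $0$ maps this subalgebra isomorphically to $\fg$. So it equals $\Ad(g^{-1})\fg$ for a holomorphic $g$ with $g(0)=1$. Then $\Omega\circ g^{-1}$ is an eigenvector of $\fg[\l^{-1}]$. This Lie algebra is perfect, so $\Omega\circ g^{-1}=v_0^*$.

Now consider the general case, in which $R\neq A_1$. By Carter's lemma \cite[Lemma 2]{Car72}, $w_b$ is a product of $n_b=\codim\fh^{w_b}$ reflections. For small $\delta>0$ replace each $b$ by the points $b+j\delta$, $1\leq j\leq n_b$, with these reflections as monodromies. The new monodromy group is generated by reflections and is transitive on $R$, so it is $W$. By Theorem \ref{genus}(2) and Remark \ref{uniq}, the new covering $X_\delta$ has a unique phase factor $a_\delta$. The first case applies to it.

After a finite base change in $\delta$, the coverings $X_\delta$, with marked fiber over $\l=0$, form an algebraic family by the Riemann existence theorem. Over $B^\circ$ this family extends to $\delta=0$ with fiber $X^\circ$. By uniqueness, $a_\delta$ is a rational function on the fiber square of the family. Its order along the irreducible divisor $X^\circ\times X^\circ$ changes sign under $p\mapsto-p$, so it is zero. Hence the functions $u_{\a\b}$ remain units at $\delta=0$. The limit of $a_\delta$ is therefore a phase factor of $X$, and so it is $a$.

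We may thus choose $q_\delta\to q$, and then $\Omega_\delta\to\Omega$ pointwise on $\calF$. We know that $\Omega_\delta=v_0^*\circ g_\delta$. The adjoint action of $g$ in the central extension is
\begin{equation}\label{adj}
g\,x(\mu)\,g^{-1}=(\Ad(g(\mu))x)(\mu)+(g^{-1}g_\l(\mu),x).
\end{equation}
So $g_\delta^{-1}\p_\l g_\delta$ is orthogonal to $\fh$, and its inner product with $e_\a$ is $e^{q_\delta(p,p)/2}$. These converge, so $g_\delta\to g$ and $\Omega=v_0^*\circ g$.

\smallskip
(3) Let $V(s)=\exp\sum s_jJ_j$. Wilson's $\tau_f(s)$ is the scalar by which the natural lifts of the two sides of $V(s)f^{-1}=M^{-1}E$ differ, where $M\in L_-(G)$ and $E\in L_+(G)$. In the level one representation of the loop group \cite{PreSeg86}, $E$ fixes $v_0$ and $M$ fixes $v_0^*$. So
$$\tau_f(s)=v_0^*\big(V(s)f^{-1}v_0\big).$$
By \eqref{mc}, (2) and \eqref{adj},
$$\tau\Big(\sum s_jy_j\Big)=v_0^*\Big(V(s)\prod_i\big(1+c_i+c_ix_i(\l_i)\big)v_0\Big),$$
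where each $x_i\in\fg$ is conjugate to a root vector. It remains to see that the product applied to $v_0$ is a multiple of some $f^{-1}v_0$.

For such an $x$, the element $\xi=x/(\l-\mu)$ satisfies $\xi v_0=x(\mu)v_0$, and $\xi^2v_0=0$ by \eqref{fk}. So $(1+cx(\mu))v_0=\exp(c\xi)v_0$. Let $f\in L_-(G)$ be rational with poles in $|\l|<|\mu|$. Formula \eqref{adj} also holds for $f$. For small $c$ it shows that $(1+cx(\mu))f^{-1}v_0$ is a multiple of
$$f^{-1}\exp\Big(\frac{c'\,\Ad(f(\mu))x}{\l-\mu}\Big)v_0$$
for some $c'$. Induction on $N$ gives $f$, and setting $s=0$ gives the constant.
\end{proof}

\begin{rem}
For $E_7$ and $E_8$ we have $\Aut(R)=W$, so the condition $\Gamma\subset W$ is automatic. When $\Gamma\not\subset W$ we expect $\calL_-$ to contain a complement to $\calL_+$ that is a subalgebra, such as the one given by the $(G,\sigma)$ splitting of \cite{TerUhl16}. We have proved only statement (1) in that case.
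\end{rem}

\end{document}
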